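# Quantum hyperbolic invariants for flat bundles with any complex simple structure group

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every complex simple Lie group $G$ we construct quantum hyperbolic invariants of a closed 3-manifold with a link and an arbitrary flat $G$-bundle. They are state sums of $6j$-symbols of cyclic modules of the quantum Borel algebra, and are defined up to roots of unity of bounded order. This answers a problem of Baseilhac and Benedetti. On the way we prove the conjecture of Geer, Kashaev and Turaev for quantum Borel algebras of every type.

## 1. Introduction

Throughout, $M$ is a closed connected oriented 3-manifold and $\mathcal L\subset M$ is a non-empty link.

Kashaev [Kas] defined a state sum for $(M,\mathcal L)$ from the $6j$-symbols of cyclic modules of the Borel subalgebra of quantum $\mathfrak{sl}_2$. Baseilhac and Benedetti developed it into the *quantum hyperbolic invariants* (QHI) of flat bundles whose structure group is a Borel subgroup $B\subset SL_2(\mathbb C)$. They posed the following problem [Oh, Problem 7.18].

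> Generalize the construction of the QHI for flat principal $G$-bundles, for Lie groups $G$ different from $B$.

### Previous results

- Baseilhac and Benedetti [BB] solved the problem for $PSL_2(\mathbb C)$.
- Geer, Kashaev and Turaev [GKT] axiomatized Kashaev's construction by *$\hat\Psi$-systems*. They conjectured that quantum groups and their Borel subalgebras at odd roots of unity give such systems, and proved this for the Borel subalgebra of $\mathfrak{sl}_2$.
- Geer and Patureau-Mirand [GP] proved the conjecture for the full quantum groups, and [CGHP] extends their invariants to a field theory. There the structure group is the solvable Poisson dual of $G$.
- Karemera [Kar] treated a quotient of a two-parameter Borel algebra of $\mathfrak{sl}_3$, at special orders of the root of unity and with structure group $(\mathbb R,+)$.
- For links in $S^3$ there is a framework of Kashaev and Reshetikhin [KR], worked out for $SL_2(\mathbb C)$ in [BGPR, MR].

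For general $G$, Kinnear [Ki] constructs the expected anomaly of a three-dimensional theory with flat $G$-connections, and Negron [Ne] anticipates such a theory. To my knowledge the problem was open for every simple group of rank at least two.

### Results

Let $\mathfrak g$ be a complex simple Lie algebra with Borel subalgebra $\mathfrak b$. Let $\zeta$ be a root of unity of odd order $\ell\ge3$, with $3\nmid\ell$ in type $G_2$. Put $D=\ell^{\dim\mathfrak b}$. Let $G$ be the adjoint group, with opposite Borel subgroups $B_\pm$ and torus $T=B_+\cap B_-$. Every connected group with Lie algebra $\mathfrak g$ maps to $G$, so this is the general case.

**Theorem A.** *The generic simple ("cyclic") modules of the De Concini–Kac Borel algebra $U_\zeta(\mathfrak b)$ form a $\hat\Psi$-system satisfying all the requirements of* [GKT]. *They therefore give an invariant $\mathsf K_{\mathfrak b}(M,\mathcal L,\rho)$ of flat $B_-$-bundles, defined up to powers of $\zeta$.*

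**Theorem B.** *Assume also that $\ell$ is prime to the determinant of the Cartan matrix, and put $m=4D^4$. For every $\rho:\pi_1M\to G$ there is a charged state sum $\mathsf H(M,\mathcal L,\rho)$ whose $m$-th power depends only on $M$, the isotopy class of $\mathcal L$ and the conjugacy class of $\rho$. It has the following properties.*

1. *The $6j$-symbol at each tetrahedron is, up to a scalar, a $6j$-symbol of cyclic $U_\zeta(\mathfrak b)$-modules. Up to this scalar and isomorphisms of the face spaces, it depends only on the $G$-orbit of four flags attached to the vertices.*
2. *Suppose that $\rho$ takes values in $B_-$ and that its projection to $T$ is an $\ell$-th power in $\operatorname{Hom}(\pi_1M,T)$. Then $\mathsf H=\mathsf K_{\mathfrak b}$ up to a root of unity.*
3. *The function $\rho\mapsto\mathsf H(M,\mathcal L,\rho)^m$ commutes with $\operatorname{Aut}(\mathbb C/\mathbb Q(\zeta))$.*
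4. *The unknot in $S^3$ has $|\mathsf H|=D^{-1}$. There is a link in a lens space with $|\mathsf H|=1$ for trivial $\rho$ and $\mathsf H=0$ for another $\rho$.*

The condition on the projection in (2) is automatic if the torsion of $H_1(M;\mathbb Z)$ has order prime to $\ell$. We do not claim that $m$ is optimal. For $G=PSL_2(\mathbb C)$ and irreducible $\rho$, we do not compare $\mathsf H$ with the invariant of [BB].

### Method

The starting point is the mechanism of [Kar], which goes back to Kashaev. The Clebsch–Gordan operator $J$ of cyclic modules is normalized by its determinant, and the $6j$-symbol $S$ is defined by $J_{23}J_{12}=J_{12}J_{13}S_{23}$. It then turns out that $S$ depends only on a cross-ratio, so it has more symmetry than the grading group shows.

We prove that in every type this hidden symmetry is the whole group $G$. It lets us transport the $6j$-symbols to $G$-colored tetrahedra, where the pentagon identity holds up to a scalar. The determinant normalization forces that scalar to be a root of unity.

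## 2. Charged state sums

Tensor categories are over $\mathbb C$, in the sense of [EGNO]. We often omit $\otimes$ between objects, and write $1$ for identity morphisms.

Let $\Gamma$ be a connected complex algebraic group, regarded as an abstract group. It has no nontrivial finite quotient. Let $\Omega=\Omega^{-1}$ be a dense Zariski open subset containing no $g$ with $g^2=1$. A faithfully graded tensor category $\mathcal C=\bigoplus_{g\in\Gamma}\mathcal C_g$ has *type* $(n,d)$ if:

- $\mathcal C_1$ is finite and its simple objects are invertible;
- for $g\in\Omega$, the category $\mathcal C_g$ is semisimple with $n$ simple objects $V_i$, $i\in I_g$;
- $V_iV_j$ has length $d$ whenever $i\in I_g$, $j\in I_h$ and $gh\in\Omega$.

Since $V'$ is a quotient of $(V'V^*)V$, the invertible objects of $\mathcal C_1$ act transitively on $I_g$ from the left, and likewise from the right. Put $H^{ij}_k=\operatorname{Hom}(V_k,V_iV_j)$. For fixed degrees $g,h,gh\in\Omega$ it follows that

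$$\textstyle\sum\dim H^{ij}_k=nd\quad\text{when any one of }i,j,k\text{ is fixed and the other two vary.}\tag{2.1}$$

The requirements of [GKT] on the grading therefore hold. The sets $I_g$ are compatible with duals and products, and every finite subset of $\Gamma$ can be translated into $\Omega$. The constant weight $\mathsf b=1/nd$ satisfies $\sum_{i,j}\mathsf b^2\dim H_k^{ij}=\mathsf b$.

Label the edges of a tetrahedron with vertices $0<1<2<3$ by simple objects, and put $H_{abc}=\operatorname{Hom}(V_{ac},V_{ab}V_{bc})$. The two decompositions of $\operatorname{Hom}(V_{03},V_{01}V_{12}V_{23})$ give the *$6j$-symbol*

$$S:\bigoplus H_{013}\otimes H_{123}\longrightarrow\bigoplus H_{012}\otimes H_{023}.$$

The sums run over all labels of fixed degrees, so $S$ has size $n^3d^2$.

Suppose that $\mathcal C$ is pivotal. No $V_i$ is self-dual, so the pivotal dualities give maps $\cup_i:\mathbf1\to V_iV_{i^*}$ and $\cap_i:V_iV_{i^*}\to\mathbf1$. Let $\check H=\bigoplus H^{ij}_k$ and $\hat H=\bigoplus\operatorname{Hom}(V_iV_j,V_k)$. Composition pairs them and gives a symmetric form on $\check H\oplus\hat H$. Define involutions $A,B$ exchanging the two summands by

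$$Ax=(\cap_{i^*}\otimes1)(1\otimes x),\qquad Bx=(1\otimes\cap_j)(x\otimes1)\qquad(x\in H^{ij}_k).$$

Put $L=A^*A$ and $R=B^*B$. Pivotality gives $ABA=BAB$. So the operator $C=(AB)^3$ of [GKT] is $1$, and we take $C^{1/2}=1$.

A *$\hat\Psi$-system* is then given by a symmetric label-preserving square root $R^{1/2}$ of $R$ such that $BR^{1/2}B=R^{-1/2}$ and, with $L^{1/2}=BAR^{-1/2}AB$,

$$R^{1/2}_{012}R^{1/2}_{023}S=SR^{1/2}_{013},\qquad L^{1/2}_{012}R^{1/2}_{023}S=SL^{1/2}_{013}R^{1/2}_{123},\qquad L^{1/2}_{023}S=SL^{1/2}_{013}L^{1/2}_{123}.\tag{2.2}$$

Put $\mathfrak q=R^{1/2}BL^{1/2}BL^{-1/2}$.

Take a triangulation of $M$ by embedded tetrahedra in which $\mathcal L$ is a subcomplex containing every vertex, and order the vertices. Represent $\rho:\pi_1M\to\Gamma$ by a cocycle with values in $\Omega$.

A *charge* assigns half-integers to the edges of each tetrahedron. They are equal on opposite edges and sum to $1/2$ on each face. Their sum around an edge is $0$ for edges of $\mathcal L$ and $1$ for other edges. A charge has a class in $H^1(M;\mathbb Z/2)$, which we take to be zero. All these data exist [BB].

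Let $a,c$ be the charges of the edges $01,12$ of a tetrahedron. According to its orientation, assign to it

$$R_{023}^cR_{012}^{-a}\,S\,L_{123}^{-a}R_{123}^{-c}\qquad\text{or}\qquad R_{123}^{-c}L_{123}^{-a}\,S^{-1}R_{012}^{-a}R_{023}^c.\tag{2.3}$$

Contract along the faces, sum over all edge labels, and multiply by $\mathsf b$ for each edge of $\mathcal L$. Call the result $\mathsf K_{\mathcal C}$. We have omitted some powers of $\mathfrak q$ used in [GKT], which do not affect the next statement.

**Theorem 2.1** ([GKT, Theorem 29]). *Suppose that $\mathfrak q$ is a scalar $\tau$ on $\hat H$ and $\tau^{-1}$ on $\check H$. Then, up to powers of $\tau$, the number $\mathsf K_{\mathcal C}$ depends only on $M$, the isotopy class of $\mathcal L$ and the conjugacy class of $\rho$.*

## 3. A criterion for the square roots

We use the twisted trace of [GKP] and a form of Radford's isomorphism. We derive what we need, because we must allow a scalar defect.

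Let $\pi:P_0\to\mathbf1$ be the projective cover and $\iota_0:\alpha\to P_0$ its socle. The object $\alpha$ is invertible, and projective objects are injective [EGNO, Chapter 6].

Let $P$ be projective, $u:\alpha\to P$ and $f:P\to\mathbf1$. Lift $f$ to $\tilde f:P\to P_0$ and define a scalar by $\tilde fu=(u,f)\iota_0$. It is independent of the lift, because $u$ extends to $P_0$ and a non-invertible endomorphism of $P_0$ kills the socle. This pairing is natural in $P$. It is perfect, as one checks on indecomposable $P$.

Let $j_X:X\to X^{**}$ be a natural isomorphism with $j_{XY}=c(g,h)\,j_X\otimes j_Y$ for $X,Y$ of degrees $g,h$. Here $c$ is a scalar, equal to $1$ if $g$ or $h$ is $1$. The maps $\widetilde{\mathrm{ev}}_X:XX^*\to\mathbf1$ and $\widetilde{\mathrm{coev}}_X:\mathbf1\to X^*X$ are defined using $j_X$ and $j_X^{-1}$ respectively. For $f:P\to X$, $u:\alpha X\to P$ and $v:X\alpha\to P$, put

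$$(u,f)^R=\big((u\otimes1)(1\otimes\mathrm{coev}_X),\ \widetilde{\mathrm{ev}}_X(f\otimes1)\big),$$

$$(v,f)^L=\big((1\otimes v)(\widetilde{\mathrm{coev}}_X\otimes1),\ \mathrm{ev}_X(1\otimes f)\big).$$

Both pairings are perfect and natural in $P$ and $X$. There are enough injectives, so there is a unique natural isomorphism $r_X:\alpha X\to X\alpha$ with $(vr_X,f)^R=(v,f)^L$.

**Lemma 3.1.** *We have $r_{XY}=c(g,h)^{-2}(1\otimes r_Y)(r_X\otimes1)$. In particular, $r$ is a half-braiding if $j$ is pivotal.*

*Proof.* Pair $w:X\alpha Y\to P$ with $f:P\to XY$ by bending $X$ to the left and $Y$ to the right. By the definition of $r_X$, the result is $c^{-1}(w(r_X\otimes1),f)^R$. By the definition of $r_Y$, it is $c\,(w(1\otimes r_Y^{-1}),f)^L$. Compare the two expressions. ∎

We will also use the following observation.

$(*)$ Let $\xi$ be a natural automorphism of the identity that is trivial on $\mathcal C_1$ and multiplicative up to scalars depending on degrees. Then $\xi$ is a scalar on each $\mathcal C_g$. To see this, tensor with a simple object of degree $g^{-1}$.

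**Proposition 3.2.** *Let $\mathcal C$ be pivotal of type $(n,d)$. Suppose that $(\alpha,r)\cong(\beta,\sigma)^{\otimes2}$ in the center of $\mathcal C$. Suppose that the object $\beta\in\mathcal C$ and the scalar $\varepsilon=\sigma_\beta$ have odd order. Then $\mathcal C$ has a $\hat\Psi$-system to which Theorem 2.1 applies, with $\tau$ the square root of $\varepsilon^{-1}$ of odd order.*

*Proof.* **Step 1: the operators.** For $u:\alpha P\to P$ put $\mathsf t(u)=(u,1)^R$. Naturality gives $\mathsf t(fu)=\mathsf t(u(1\otimes f))$ for maps between projectives. It also shows that $\mathsf t$ is unchanged by right partial traces.

By perfectness there is a unique isomorphism $\varphi_i:\alpha V_i\to V_i$ with $\mathsf t(\varphi_i)=1$. Since $\beta$ is a power of $\alpha$, there is $\psi_i:\beta V_i\to V_i$ with $\psi_i(1\otimes\psi_i)=\varphi_i$. It is unique up to sign.

For $X=V_{i_1}\cdots V_{i_s}$, let $\psi^{(p)}:\beta X\to X$ move $\beta$ past $p-1$ factors by $\sigma$ and then apply $\psi_{i_p}$. Define $\varphi^{(p)}$ in the same way from $r$. Multiplicativity and naturality of $\sigma$ give

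$$\varphi^{(p)}=\psi^{(p)}(1\otimes\psi^{(p)}),\qquad\psi^{(2)}(1\otimes\psi^{(1)})=\varepsilon\,\psi^{(1)}(1\otimes\psi^{(2)}).\tag{3.1}$$

For $x\in H^{ij}_k$ define

$$R^{1/2}x=\psi^{(1)}(1\otimes x)\psi_k^{-1},\qquad\Lambda x=\psi^{(2)}(1\otimes x)\psi_k^{-1}.\tag{3.2}$$

Extend both to symmetric operators. For $y:V_iV_j\to V_k$ this means

$$(R^{-1/2}y)\psi^{(1)}=\psi_k(1\otimes y)=(\Lambda^{-1}y)\psi^{(2)}.\tag{3.3}$$

The scalar $\langle Rx,y\rangle=\langle Bx,By\rangle$ is the right partial trace of $xy$. Hence

$$\langle Rx,y\rangle=\mathsf t(xy\varphi^{(1)})=\mathsf t(y\varphi^{(1)}(1\otimes x))=\langle\varphi^{(1)}(1\otimes x)\varphi_k^{-1},y\rangle.$$

So $(R^{1/2})^2=R$. The mirror computation, with $\varphi_ir^{-1}$ in place of $\varphi_i$, gives $\Lambda^2=L$.

**Step 2: the signs.** The space $\operatorname{Hom}(\beta,V_iV_{i^*})$ is spanned by $z_i=\psi^{(1)}(1\otimes\cup_i)$. Define $\tau_i$ by

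$$\psi^{(2)}(1\otimes\cup_i)=\tau_i\,\psi^{(1)}(1\otimes\cup_i).\tag{3.4}$$

By (3.1), $\varphi^{(2)}(1\otimes\cup_i)=\varepsilon\tau_i^2\varphi^{(1)}(1\otimes\cup_i)$. Pair both sides with $\cap_i$. Since $(\varphi_{i^*}r^{-1},1)^L=1=(\varphi_i,1)^R$, we get $\tau_i^2=\varepsilon^{-1}$.

Next consider the rotation $\operatorname{Hom}(\beta,XY)\to\operatorname{Hom}(\beta,YX)$, as in [NS]:

$$z\mapsto(1\otimes1\otimes\widetilde{\mathrm{ev}}_Y)(1\otimes z\otimes1)(\sigma_Y\otimes1)(1\otimes\mathrm{coev}_Y).$$

It sends $z_{i^*}$ to $\tau_iz_i$. Rotating two factors in turn is the same as rotating their product. For $X=\mathbf1$, sliding $z$ around the partial trace shows that the rotation is multiplication by $\varepsilon\dim\beta$. Thus $\tau_i\tau_{i^*}=\varepsilon\dim\beta$.

The ratio $\tau_{i^*}/\tau_i=\varepsilon^2\dim\beta$ has odd order and square $1$, so it equals $1$. Changing the sign of $\psi_{i^*}$ changes the signs of both $\tau_i$ and $\tau_{i^*}$. We can therefore arrange that $\tau_i=\tau$ for all $i$.

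The map $(1\otimes\cap_{i^*})\psi^{(p)}(1\otimes\cup_i\otimes1)$ equals $\psi_i$ for $p=1,3$, and $\tau\psi_i$ for $p=2$. Since $\operatorname{Hom}(\beta V_{i^*}V_i,\mathbf1)$ is a line, it follows that

$$\cap_{i}\psi^{(1)}=\tau\cap_{i}\psi^{(2)}\quad\text{for all }i.\tag{3.5}$$

**Step 3: the identities.** Formulas (3.2) and (3.3) give $BR^{1/2}B=R^{-1/2}$ and $A\Lambda A=\Lambda^{-1}$. For $x\in\check H$, formula (3.5) gives

$$(B\Lambda x)\psi^{(1)}=\tau(Bx)\psi^{(2)},\qquad(AR^{1/2}x)\psi^{(2)}=\tau^{-1}(Ax)\psi^{(1)}.$$

By (3.3), these say that on $\hat H$

$$B\Lambda B=\tau R^{-1/2}\Lambda=AR^{-1/2}A.\tag{3.6}$$

Conjugating the first equality by $B$ and the second by $A$ gives (3.6) on $\check H$, with $\tau^{-1}$ in place of $\tau$. Hence $\Lambda=L^{1/2}$, and $\mathfrak q$ is $\tau$ on $\hat H$ and $\tau^{-1}$ on $\check H$.

Finally, consider the operator $f\mapsto\psi^{(p)}(1\otimes f)\psi_{03}^{-1}$ on $\operatorname{Hom}(V_{03},V_{01}V_{12}V_{23})$. Writing it in the two decompositions, for $p=1,2,3$, gives the three equalities (2.2). ∎

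**Lemma 3.3.** *In this situation:*

1. *$\mathsf K_{\mathcal C}$ does not depend on the remaining signs of the $\psi_i$.*
2. *If $j$ is multiplied by a character $\chi$ of $\Gamma$, and $\sigma$ by $\chi^{-1}$, then $\mathsf K_{\mathcal C}$ changes at most by a sign.*
3. *If $\tau=1$, then $\mathsf K_{\mathcal C}$ may be computed from any vertex orders on the tetrahedra that agree on common faces.*

*Proof.* (1) Signs $s_e$ multiply (2.3) by $s_{02}s_{13}\prod_es_e^{2c(e)}$, where $c(e)$ is the charge. The last products cancel around each edge. The factor $s_{02}s_{13}$ is the product of $s_{ac}$ over the four faces $abc$, and every face occurs twice.

(2) For $g\in\Omega$ choose $y_g^2=\chi(g)$ with $y_{g^{-1}}=y_g^{-1}$, and divide $\psi_i$ by $y_g$ for $i\in I_g$. This preserves (3.4). It multiplies $R^{1/2}_{abc}$ by $\pm y_{bc}$ and $L^{1/2}_{abc}$ by $\pm y_{ab}^{-1}$, with signs depending only on degrees. The $y$'s cancel in (2.3).

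(3) Put $\mathsf A=AL^{-1/2}$ and $\mathsf B=BR^{-1/2}$, which are symmetric involutions. By the symmetry relations [GKT, (50)–(52)], exchanging two consecutive vertices changes (2.3) only on the faces containing both. On such a face it acts by $\mathsf A$ if they are the first two vertices, and by $\mathsf B$ otherwise. Step 3 gives $\mathsf{ABA}=ABA=BAB=\mathsf{BAB}$. So these operators identify the spaces for the six orders of a face consistently, and they preserve the pairing. ∎

## 4. Cyclic modules: proof of Theorem A

Let $Q$ be the root lattice, with short roots of squared length $2$, so that $T=\operatorname{Hom}(Q,\mathbb C^*)$. The algebra $U=U_\zeta(\mathfrak b)$ has generators $K_\lambda$ ($\lambda\in Q$) and $E_i$. They satisfy the quantum Serre relations and

$$K_\lambda E_i=\zeta^{(\lambda,\alpha_i)}E_iK_\lambda,\qquad\Delta K_\lambda=K_\lambda\otimes K_\lambda,\qquad\Delta E_i=E_i\otimes1+K_{\alpha_i}\otimes E_i.$$

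This section works unchanged for any lattice between $Q$ and the weight lattice.

We use the following facts from [DKP]. The elements $K_\lambda^\ell$ and $E_\gamma^\ell$, for positive roots $\gamma$, generate a central Hopf subalgebra $Z_0$. The algebra $U$ is a domain, free of rank $D$ over $Z_0$. The group $\Gamma=\operatorname{Spec}Z_0$ is isomorphic to a Borel subgroup, with maximal torus given by $E_\gamma^\ell=0$.

Let $U_x$ be the fiber at $x\in\Gamma$, and put $\mathcal D=\bigoplus_x\operatorname{Rep}U_x$. Its neutral component is $\mathcal B=\operatorname{Rep}u(\mathfrak b)$, where $u(\mathfrak b)$ is the small quantum Borel algebra. For $t\in T$, let $\mathbb C_t$ be the one-dimensional module with $K_\lambda=t(\lambda)$. Write $\mathbb C_\mu$ when $t=\zeta^{(\mu,\cdot)}$. The simple objects of $\mathcal B$ are one-dimensional.

The generic fiber of $U$ is a division algebra in characteristic zero, so it is separable. Hence $U_x$ is semisimple, with a constant number $n$ of simple modules, for $x$ in a dense open set. By the transitivity noted in Section 2, these modules have a common dimension $d$, and $nd^2=D$. After shrinking the open set, $\mathcal D$ has type $(n,d)$.

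Let $\varpi\in Q$ be $(\ell-1)/2$ times the sum of the positive roots. The element $K_{2\varpi}$ implements the square of the antipode, so it makes $\mathcal D$ pivotal. The module $P_0$ is the positive part of $u(\mathfrak b)$, and its socle is the line of top degree $2\varpi$. Thus $\alpha\cong\beta^{\otimes2}$ for $\beta=\mathbb C_\varpi$.

Let $\sigma_X:\beta X\to X\beta$ be the flip composed with the action of $K_{-\varpi}$ on $X$. This is a half-braiding, with $\varepsilon=\zeta^{-(\varpi,\varpi)}$. It remains to show that its square is $r$. Their ratio is a monoidal automorphism $\xi$ of the identity.

Take $X=\mathbb C_t$ and put $a=t(2\varpi)$. Then

$$(\iota_0\otimes1,\pi\otimes1)^R=a,\qquad(1\otimes\iota_0,1\otimes\pi)^L=a^{-1}.$$

The isomorphism $P_0X\to XP_0$ given by $u\otimes v\mapsto t(\deg u)\,v\otimes u$ respects the projections to $X$. On the socle it is $a$ times the flip. So $((1\otimes\iota_0)\circ\mathrm{flip},1\otimes\pi)^R=1$, and $r_X=a^{-1}\mathrm{flip}$. Hence $\xi_X=1$.

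On $\mathcal B$, the automorphism $\xi$ is given by a grouplike element on which every character is trivial, so $\xi=1$ there. By $(*)$, $\xi$ is a character of $\Gamma$. It is trivial on the maximal torus, whose conjugates generate $\Gamma$. Thus $\xi=1$, and Proposition 3.2 proves Theorem A, with $\mathsf K_{\mathfrak b}=\mathsf K_{\mathcal D}$. ∎

## 5. Extending the grading to $G$

From now on $\ell$ is prime to the Cartan determinant. The form on $Q/\ell Q$ is then nondegenerate. In particular, the identity of $\mathcal B$ has no nontrivial monoidal automorphism. The flag variety enters this section much as in the family of small quantum Borel categories of Negron and Pevtsova [NP].

### 5.1. The action on the center

Let $u(\mathfrak g)$ be the small quantum group. The standard description of the double of $u(\mathfrak b)$ gives

$$\mathcal Z(\mathcal B)\simeq\operatorname{Rep}u(\mathfrak g)\boxtimes\mathcal T.$$

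The first factor carries the $R$-matrix half-braiding. The category $\mathcal T$ is semisimple, with simple objects $(\mathbb C_\lambda,K_{-\lambda})$ for $\lambda\in Q/\ell Q$. These are all the invertible objects of $\mathcal Z(\mathcal B)$. Since $u(\mathfrak g)$ has no nontrivial central grouplike element, double braiding identifies them with the monoidal automorphisms of the identity of $\mathcal Z(\mathcal B)$.

The group $G$ acts on $\operatorname{Rep}u(\mathfrak g)$ by braided autoequivalences [AG, DEN]. We recall the construction in a form that also applies to $\mathcal B$.

Let $\mathcal W$ be the class of finite-dimensional modules over Lusztig's divided power algebra with weights in $Q$. For $W,W'\in\mathcal W$, the quantum Frobenius map [Lu] makes $\operatorname{Hom}_{u(\mathfrak g)}(W,W')$ a $G$-module. Compatibly, it makes $\operatorname{Hom}_{u(\mathfrak b)}(W,W')$ a $B_+$-module. Composition is equivariant. So is the tensor product, since the flip with a Frobenius pullback is a module map. The braiding is invariant.

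Thus $G$ and $B_+$ act on the two full monoidal subcategories with objects $\mathcal W$, fixing the objects. Both subcategories contain projective generators, obtained by tensoring with the Steinberg module. So the actions extend by right exactness to $\operatorname{Rep}u(\mathfrak g)$ and to $\mathcal B$. Let $G$ act on $\mathcal Z(\mathcal B)$ through the first factor.

### 5.2. The extension

We use two results on finite tensor categories.

- For an invertible exact $\mathcal B$-bimodule category $\mathcal M$, left and right multiplication each identify $\mathcal Z(\mathcal B)$ with the category of bimodule endofunctors of $\mathcal M$. Comparing them gives a bijection from classes of such $\mathcal M$ to classes of braided autoequivalences of $\mathcal Z(\mathcal B)$ [DN1].
- The components of a faithfully graded extension of $\mathcal B$ are such bimodule categories, and the product identifies their relative tensor products with components [ENO, DN2]. Finiteness of the grading group plays no role here.

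A *$g$-bimodule* is such an $\mathcal M$ together with isomorphisms of bimodule functors

$$e_{X,Z}:X\otimes Z\to g(Z)\otimes X\qquad(X\in\mathcal M),$$

natural and multiplicative in $Z\in\mathcal Z(\mathcal B)$. By the first result, a $g$-bimodule $\mathcal A_g$ exists for every $g\in G$.

Two choices of $e$ differ by a monoidal automorphism of the identity of $\mathcal Z(\mathcal B)$. A bimodule autoequivalence is multiplication by some $\mathbb C_\lambda$, and it changes $e$ by the corresponding double braiding. So by §5.1, *any two $g$-bimodules are equivalent, and the equivalence is unique up to isomorphism*. That isomorphism is unique up to a scalar.

Now $\mathcal A_g\boxtimes_{\mathcal B}\mathcal A_h$ is a $gh$-bimodule. As in [ENO, §8], uniqueness gives products $\mathcal A_g\times\mathcal A_h\to\mathcal A_{gh}$ and associators on $\mathcal A=\bigoplus\mathcal A_g$. The pentagon commutes up to a scalar $4$-cocycle $\nu$ on $G$.

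We take $\mathcal A_1=\mathcal B$ and use the bimodule constraints whenever one degree is $1$. Then $\nu$ is *reduced*, meaning that it equals $1$ when an argument is $1$. Since $G$ fixes $\mathcal T$, the maps $e^{-1}$ give each $\mathbb C_\lambda$ a half-braiding with all of $\mathcal A$. We denote it by $\sigma$.

**Lemma 5.1.** *For $b\in B_+$, the category $\mathcal A_b$ contains an invertible object $O_b$.*

*Proof.* Twist the right action on $\mathcal B$ by the autoequivalence $b$ of §5.1. The resulting bimodule corresponds to the autoequivalence of $\mathcal Z(\mathcal B)$ induced by $b$. On $\mathcal W$, and hence on $\operatorname{Rep}u(\mathfrak g)$, this is the action of $b\in G$. On $\mathcal T$ it is trivial, because $\mathcal T$ has finitely many classes of braided autoequivalences and $B_+$ has no finite quotient. So this bimodule is $\mathcal A_b$, and we take $O_b=\mathbf1$. ∎

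For $x\in\Gamma$ define $t_x\in T$ by $t_x(\lambda)=x(K_\lambda^\ell)$. Consider the connected group $\tilde\Gamma=\{(x,t)\in\Gamma\times T:t^\ell=t_x\}$. Let $\tilde{\mathcal D}$ be the pullback of $\mathcal D$ to $\tilde\Gamma$.

**Lemma 5.2.** *There is an isomorphism $\iota:\Gamma\to B_-$ such that $\tilde{\mathcal D}_{(x,t)}$ is an $\iota(x)$-bimodule, compatibly with tensor products.*

*Proof.* Write the quasi-$R$-matrix [Ja, Chapters 7–8] as the ordered product

$$\Theta=\prod_\gamma\sum_{p\ge0}(-1)^p\zeta_\gamma^{-p(p-1)/2}(\zeta_\gamma-\zeta_\gamma^{-1})^p\,F_\gamma^{(p)}\otimes E_\gamma^p,\qquad\zeta_\gamma=\zeta^{(\gamma,\gamma)/2}.$$

Its first leg lies in Lusztig's integral form and its second in the De Concini–Kac form. Its intertwining and coproduct identities therefore specialize to $\zeta$. For $X\in\mathcal D$ and $W\in\mathcal W$, we obtain $U$-linear isomorphisms

$$e_{X,W}(v\otimes w)=\Theta(w\otimes K_{-\mu}v)\qquad(w\text{ of weight }\mu),$$

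multiplicative in $X$ and in $W$.

On a Frobenius pullback $N$, the element $F_\gamma^{(p)}$ acts as zero unless $p=\ell s$. In that case it acts as $f_\gamma^s/s!$, for a root vector $f_\gamma\in\mathfrak g_{-\gamma}$. So if $X$ has degree $x$, then $e_{X,N}(v\otimes y)=\iota(x)y\otimes v$, where

$$\iota(x)=\prod_\gamma\exp\big(-(\zeta_\gamma-\zeta_\gamma^{-1})^\ell\,x(E_\gamma^\ell)f_\gamma\big)\cdot t_x^{-1}.$$

This is a bijection $\Gamma\to B_-$. It is a homomorphism by multiplicativity in $X$.

Take $N=\operatorname{Hom}_{u(\mathfrak g)}(W,W')$. Naturality for the evaluation $N\otimes W\to W'$ gives

$$e_{X,W'}(1\otimes f)=(\iota(x)f\otimes1)\,e_{X,W}\qquad(f\in N).$$

So $e$ extends to the required structure on $\operatorname{Rep}u(\mathfrak g)$.

For $\mathbb C_\lambda\in\mathcal T$, use the inverse of the half-braiding $t(\lambda)K_{-\lambda}$. It depends only on $\lambda$ modulo $\ell Q$. The two structures combine, because this half-braiding is natural with respect to the $U$-linear maps $e_{X,W}$. ∎

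Identify $\Gamma$ with $B_-$ by $\iota$. Let $\Omega\subset G$ be the big cell $B_+w_0B_+$ with the elements of square $1$ removed. Call $(g_0,\dots,g_k)$ *generic* if $g_a^{-1}g_b\in\Omega$ for all $a\ne b$. The flags attached to it are the $g_aB_+$.

**Corollary 5.3.** *The category $\mathcal A$ satisfies the three conditions defining type $(n,d)$, and (2.1). Its $6j$-symbols satisfy Theorem B(1).*

*Proof.* By Lemma 5.1, the abelian category $\mathcal A_g$ depends only on $B_+gB_+$. The big cell meets $B_-$ in a dense open set. So by Lemma 5.2, $\mathcal A_g$ is semisimple with $n$ simple objects on the whole big cell.

Given a generic tuple, choose $h\in G$ with $hg_a=x_ab_a\in B_-B_+$ for all $a$. The functors $X\mapsto O_{b_a}XO_{b_c}^{-1}$ identify $\mathcal A_{g_a^{-1}g_c}$ with $\mathcal D_{x_a^{-1}x_c}$. They respect products, and they respect associators up to scalars depending on degrees. The flags $x_aB_+$ are the translates $hg_aB_+$. All the assertions follow. ∎

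## 6. The determinant normalization

We view cochains of $G$ as invariant functions of tuples $(g_0,\dots,g_k)$.

**Lemma 6.1.** *A reduced cocycle equal to $1$ on generic tuples is the coboundary of a reduced cochain equal to $1$ on generic tuples. The same holds for $\tilde\Gamma$, with the preimage of $\Omega$.*

*Proof.* This is the usual general position argument. Generic tuples span a subcomplex of the normalized bar resolution. It is itself a free resolution of $\mathbb Z$, because any finite set of generic tuples can be coned off by a generic point. The quotient is an acyclic complex of free modules, bounded below, so it is contractible. ∎

Call an associator *normalized* if, for some bases of the spaces $H^{ij}_k$, we have $(\det S)^{2d}=1$ for every generic quadruple. The even exponent makes the ordering of the bases irrelevant.

The associators of $\mathcal D$ and $\tilde{\mathcal D}$ are normalized. Indeed, for fixed degrees consider the Clebsch–Gordan isomorphism

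$$J:\bigoplus_{i,j,k}V_k\otimes H^{ij}_k\to\bigoplus_{i,j}V_i\otimes V_j,$$

and choose bases with $\det J=\pm1$. By (2.1), each $J$ in the identity $J_{23}J_{12}=J_{12}J_{13}S_{23}$ occurs as a direct sum of $nd$ copies. The operator $S$ occurs as a sum of $d$ copies. So $(\det S)^d=\pm1$.

For $k\ge1$ put $\mathcal A^{[k]}=\bigoplus_g\mathcal A_g^{\boxtimes k}$, with the product and associator taken factor by factor. Its pentagon defect is $\nu^k$.

**Proposition 6.2.** *The associator of $\mathcal A$ can be chosen normalized and with $\nu^{m/2}=1$. Then $\mathcal A^{[m/2]}$ and $\mathcal E=\mathcal A^{[m]}$ are $G$-graded tensor categories. Up to graded tensor equivalence, $\mathcal E$ is independent of all choices, and its pullback to $\tilde\Gamma$ is $\tilde{\mathcal D}^{[m]}$.*

*Proof.* Choose bases, and rescale the associator on each generic quadruple so that $\det S=\pm1$. For a generic quintuple, the pentagon acts on

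$$\bigoplus\operatorname{Hom}(V_{04},V_{01}V_{12}V_{23}V_{34}),$$

a space of dimension $n^4d^3$. By (2.1), each of its five maps is a direct sum of $nd$ copies of a $6j$-symbol, up to permutations of the bases. Hence $\nu^{2n^4d^3}=1$ on generic tuples. This exponent divides $m/2=2(nd^2)^4$.

By Lemma 6.1, $\nu^{m/2}=\delta\eta$ with $\eta=1$ on generic tuples. Divide the associator by an $(m/2)$-th root of $\eta$, chosen to be $1$ wherever $\eta=1$. Now $\nu^{m/2}=1$ everywhere, so both powers are monoidal categories.

They are also rigid. Write $\mathcal C$ for either one. Right multiplication identifies $\mathcal C_h$ with the category of $\mathcal C_1$-module functors $\mathcal C_g\to\mathcal C_{gh}$. Such functors have both adjoints, because the module categories are exact. The adjoints give the duals.

Next let $\mathcal A'$ be a second choice. By §5.2 we may identify its components and products with those of $\mathcal A$. The associators then differ by a reduced $3$-cochain $\omega$.

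A change of bases with determinant $\kappa$ on $\bigoplus_{i,j,k}H^{ij}_k$ multiplies $\det S$ by $(\delta\kappa)^{\pm nd}$, again by (2.1). Both associators are normalized, so on generic tuples

$$\omega^{2n^3d^3}=(\delta\kappa)^{2nd^2}$$

for some $2$-cochain $\kappa$. Dividing $\omega$ by the coboundary of an $(n^2d)$-th root of $\kappa$, we get $\omega^m=1$ on generic tuples. Since $\omega^m$ is a cocycle, Lemma 6.1 shows that it is a coboundary. So $\mathcal A'^{[m]}\simeq\mathcal E$.

By Lemma 5.2, the same argument applies to $\tilde{\mathcal D}$ and the pullback of $\mathcal A$. ∎

Determinants are used in a similar way to bound the order of obstructions in [ENO, §8].

## 7. Proof of Theorem B(1)–(3)

For $k=m/2$ or $m$, give $\beta^{\boxtimes k}$ the half-braiding $\sigma^{\boxtimes k}$ in $\mathcal A^{[k]}$. The square of this object is the socle $\alpha$ for $\mathcal A^{[k]}$.

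**Lemma 7.1.** *The category $\mathcal E$ has a unique pivotal structure. It satisfies the hypotheses of Proposition 3.2, with $\tau=1$.*

*Proof.* Put $\mathcal C=\mathcal A^{[m/2]}$. The pivotal structure of $\mathcal C_1$ makes the double dual a bimodule autoequivalence of each $\mathcal C_g$. It is therefore multiplication by an invertible central object $Y_g$.

The double dual is monoidal, and $G$ fixes the invertible central objects. So $g\mapsto Y_g$ is a homomorphism to a finite group, and hence is trivial.

We obtain isomorphisms of bimodule functors $j_X:X\to X^{**}$ on all components. The maps $j_{XY}$ and $j_X\otimes j_Y$ are isomorphisms between the same two bimodule equivalences. So $j_{XY}=c(g,h)\,j_X\otimes j_Y$ for a scalar $c$.

Let $\xi$ be the ratio of $r$ to the half-braiding of $(\beta^{\boxtimes m/2})^{\otimes2}$. By Lemma 3.1, $\xi_{XY}=c^{-2}\xi_X\otimes\xi_Y$. On $\mathcal C_1$ it is monoidal, hence trivial. By $(*)$ it is a scalar $\xi(g)$ on $\mathcal C_g$, and

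$$c(g,h)^2=\xi(g)\xi(h)/\xi(gh).$$

Therefore $\xi(g)\,j\boxtimes j$ is a pivotal structure on $\mathcal E=\mathcal C^{[2]}$.

By $(*)$, a monoidal automorphism of the identity of $\mathcal E$ is a character of the perfect group $G$, so it is trivial. Hence the pivotal structure is unique, and so is the half-braiding on $\alpha$. This gives $(\alpha,r)\cong(\beta^{\boxtimes m},\sigma^{\boxtimes m})^{\otimes2}$. Finally, $\varepsilon=\zeta^{-m(\varpi,\varpi)}=1$. ∎

The category $\mathcal E$ has type $(n^m,d^m)$. By Theorem 2.1, $\mathsf K_{\mathcal E}(M,\mathcal L,\rho)$ is an invariant with no phase ambiguity. We now show that it is the $m$-th power of a state sum in $\mathcal A$.

Choose one element $g$ from each pair $\{g,g^{-1}\}\subset\Omega$. Write the simple objects of $\mathcal A_g$ as $V_i=V\chi_i$, with $\chi_i\in\mathcal B$ invertible. Scale an isomorphism $\psi:\beta V\to V$ so that $\psi^{\boxtimes m}$ is a square root of $\varphi_{V^{\boxtimes m}}$, in the sense of Proposition 3.2. Put

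$$\psi_i=(\dim\chi_i)^{-1/2}\,\psi\otimes1.$$

By the partial trace property, every $\psi_{i_1}\boxtimes\dots\boxtimes\psi_{i_m}$ is a square root of the corresponding $\varphi$.

In degree $g^{-1}$, define $\psi_{i^*}$ by (3.4) with $\tau_i=1$, using any nonzero map $\mathbf1\to V_iV_{i^*}$. The products of these maps satisfy (3.4) in $\mathcal E$. So they are the square roots selected in Step 2 of Proposition 3.2.

**Definition.** Define $R^{1/2}$ and $L^{1/2}=\Lambda$ on the spaces $H^{ij}_k$ of $\mathcal A$ by (3.2). Let $\mathsf H(M,\mathcal L,\rho)$ be the state sum of Section 2 formed from these operators, the normalized $6j$-symbols of $\mathcal A$, and $\mathsf b=1/nd$.

A labeling in $\mathcal E$ is an $m$-tuple of labelings in $\mathcal A$, and every tensor and weight in $\mathsf K_{\mathcal E}$ is the corresponding product. Therefore

$$\mathsf H^m=\mathsf K_{\mathcal E}.$$

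This proves invariance. Part (1) is Corollary 5.3.

For (2), the hypothesis says that $\rho$ lifts to $\tilde\Gamma$. By Proposition 6.2, $\mathsf H^m$ and $\mathsf K_{\mathfrak b}^m$ are then state sums in the same tensor category. The two pivotal structures differ by a character $\chi$ of $\tilde\Gamma$. The two half-braidings differ by a character whose square is $\chi^{-2}$. Since $\tilde\Gamma$ has no finite quotient, that character is $\chi^{-1}$. Lemma 3.3 gives $\mathsf H^m=\pm\mathsf K_{\mathfrak b}^m$.

For (3), the quantum groups, the Frobenius map and $G$ are defined over $\mathbb Q(\zeta)$. Transport $\mathcal E$ and its degrees along an automorphism of $\mathbb C$ over $\mathbb Q(\zeta)$. The result is another output of the same construction. By Proposition 6.2, Lemma 7.1 and Lemma 3.3(1), it has the same state sums. ∎

## 8. Examples: proof of Theorem B(4)

**The unknot.** Glue two tetrahedra along their boundaries. Let $\mathcal L$ consist of the edges $01,12,23,03$, and take $a=c=0$. Then

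$$\mathsf H=(nd)^{-4}\operatorname{tr}(S^{-1}S)=(nd)^{-4}n^3d^2=D^{-1}.$$

**A lens space.** Write $S^3$ as the join of two $2\ell$-gons with vertices $p_i$ and $p'_j$. Let $M$ be the quotient by $(i,j)\mapsto(i+2,j-2)$, and let $\mathcal L$ be the image of the two polygons. Order each tetrahedron by $p_i<p_{i+1}<p'_j<p'_{j+1}$ and take $a=c=0$. Lemma 3.3(3), applied to $m$-th powers, allows these orders.

Each component of $\mathcal L$ has two edges. For the first component, let $V$ be the direct sum, over all labels, of the product of its two edge objects. Define $W$ likewise for the second. The degree $h$ of $V$ is the holonomy of a generator of $\pi_1M=\mathbb Z/\ell$. Let $k_s$ be the degree of the edge $p_{2s}p'_0$, and put

$$F_s=\bigoplus_{X}\operatorname{Hom}(X,VXW),\qquad N_s=\bigoplus_{X,X'}\operatorname{Hom}(X,VX')\otimes\operatorname{Hom}(X',XW).$$

Here $X$ and $X'$ run over the simple objects of degrees $k_s$ and $k_{s+1}$. The maps $v\otimes w\mapsto(1\otimes w)v$ and $v\otimes w\mapsto(v\otimes1)w$ identify $N_s$ with $F_s$ and with $F_{s+1}$.

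Let $Z(V,W)$ be the trace of the resulting composite $F_\ell\to\dots\to F_0=F_\ell$. Grouping the tetrahedra into $2\times2$ blocks gives $\mathsf H=(nd)^{-4}Z(V,W)$, up to a root of unity. The spaces $F_s$ are exact in $V$ and $W$, and the maps are natural. So $Z$ is additive over composition factors in each variable.

*Trivial holonomy.* By (2) we may compute in $\mathcal D$. For one-dimensional factors $V'$ and $W'$, each step is conjugation by a linear map underlying an isomorphism $X\to V'X'$. Since $V'^{\otimes\ell}=\mathbf1$, the composite is conjugation by an automorphism of a simple module. So it is the identity, and $Z(V,W)=\dim F_0$.

Both $V$ and $W$ have dimension $(nd)^2$, and they contain all one-dimensional factors equally often. Hence $\dim F_0=(nd)^4$ and $|\mathsf H|=1$.

*Nontrivial holonomy.* Let $\mu$ be a simple root, and choose $t\in T$ with $t^\ell=\zeta^{(2\mu,\cdot)}$. Let $x$ be the degree of $\mathbb C_t$. By Lemma 5.2, $\mathbb C_t\in\tilde{\mathcal D}_{(x,t)}$ gives an invertible object $O\in\mathcal A_h$, where $h=t^{-\ell}$ satisfies $h^\ell=1$.

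The object $O^{\otimes\ell}$ is the image of $\mathbb C_{2\mu}\in\tilde{\mathcal D}_{(1,t^\ell)}$. On that component, $\mathbb C_\lambda$ has half-braiding $\zeta^{(2\mu,\lambda)}K_{-\lambda}$. The extra factor is the double braiding with $\mathbb C_{-\mu}$. So the equivalence with $\mathcal A_1$ is multiplication by $\mathbb C_{-\mu}$, and $O^{\otimes\ell}\cong\chi:=\mathbb C_\mu$.

Take $\rho$ with holonomy $h$. Every composition factor $V'$ of $V$ has the form $\mathbb C_\lambda O$, so it is invertible and $V'^{\otimes\ell}\cong\chi$. A summand $X_0$ contributes to $Z(V',W)$ only if there are isomorphisms $v_s:X_s\to V'X_{s+1}$ with $X_\ell=X_0$. They compose to an isomorphism $u:X_0\to\chi X_0$.

Choose isomorphisms $\theta_s:X_s\to X_s\chi$, with $\theta_0=\theta_\ell=\sigma_{X_0}u$. Define scalars $\kappa_s$ by

$$(1\otimes\theta_{s+1})v_s=\kappa_s(v_s\otimes1)\theta_s.$$

Use $f\mapsto(f\otimes1)\theta_s$ to identify the spaces for $W$ with those for $W\chi$. This multiplies the $s$-th step by $\kappa_s$. The product $\kappa=\prod\kappa_s$ satisfies $(1\otimes\theta_0)u=\kappa(u\otimes1)\theta_0$. Naturality of the half-braiding $\sigma$ of $\chi$ gives

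$$(u\otimes1)\theta_0=\sigma_{\chi X_0}(1\otimes u)u=\zeta^{-(\mu,\mu)}(1\otimes\theta_0)u.$$

So $\kappa=\zeta^{(\mu,\mu)}\neq1$ and $Z(V',W\chi)=\kappa Z(V',W)$. But $W\chi\cong W$, since $\chi$ permutes the labels. Hence $Z(V',W)=0$ for every $V'$, and $\mathsf H=0$. ∎
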